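# Complex structures and special holonomy on open manifolds, and the existence of generalized Killing spinors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every almost complex structure on an open manifold is homotopic to an integrable one. We then show that every U(n)-, SU(n)-, G₂- or Spin(7)-structure on an open manifold is homotopic to a torsion-free one. It follows that every spin manifold of dimension 5, 6 or 7 carries a generalized Killing spinor for some metric. In particular, every SU(2)-structure on a 5-manifold is homotopic to a hypo structure induced by an embedding in a Calabi–Yau threefold.

## 1. Introduction

A parallel spinor restricts on an oriented hypersurface to a *generalized Killing spinor*, that is, a solution of $\nabla_X\psi=\frac12A(X)\cdot\psi$ with $A$ symmetric [BGM]. In dimensions 5, 6 and 7, such spinors correspond to hypo SU(2)-structures, half-flat SU(3)-structures and cocalibrated G₂-structures. Conti and Salamon [CS] proved that every real analytic hypo structure comes from a hypersurface of a Calabi–Yau manifold. The analogous statement holds in all dimensions, and fails for general smooth data [Br, AMM].

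This leaves the question of which manifolds carry such data. Conti and Salamon answered it for invariant structures on 5-dimensional nilmanifolds. In general one must construct special holonomy on $M\times\mathbb R$. For SU(n) this leads to a problem dating from the early 1970s: does every open almost complex manifold admit a complex structure?

Manifolds are smooth, second countable and without boundary. *Open* means that no component is compact. Homotopies of $G$-structures are homotopies of sections of the frame bundle modulo $G$. Throughout, $n\ge2$.

**Theorem A.** *On an open $2n$-manifold, every almost complex structure is homotopic to an integrable one. Every $\mathrm{SL}(n,\mathbb C)$-structure is homotopic to one given by a complex structure and a holomorphic volume form.*

**Theorem B.** *Let $G$ be one of $\mathrm U(n),\mathrm{SU}(n)\subset \mathrm{SO}(2n)$, $\mathrm G_2\subset\mathrm{SO}(7)$, or $\mathrm{Spin}(7)\subset\mathrm{SO}(8)$. Every $G$-structure on an open manifold is homotopic to a torsion-free one. For $\mathrm G_2$, the holonomy can be taken to equal $\mathrm G_2$.*

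**Theorem C.** *Let $M$ be any manifold, closed or not, and let $(\dim M,G',G)$ be one of*
$$(2n-1,\ \mathrm{SU}(n-1),\ \mathrm{SU}(n)),\qquad (6,\ \mathrm{SU}(3),\ \mathrm G_2),\qquad (7,\ \mathrm G_2,\ \mathrm{Spin}(7)).$$
*Every $G'$-structure on $M$ is homotopic to the structure induced on $M\times\{0\}$ by a torsion-free $G$-structure on $M\times\mathbb R$. In particular, a 5-manifold has a hypo structure, and a 6-manifold has a half-flat structure, if and only if it is spin.*

For example, every connected closed almost complex manifold becomes complex, and even Kähler, after one point is removed. Every open spin manifold of dimension 6, 7 or 8 has a Ricci-flat metric with a parallel spinor.

The metrics are generally incomplete. This is unavoidable: by the splitting theorem, a manifold with three ends has no complete Ricci-flat metric. We do not treat Sp(n) for $n\geq2$, and we claim full holonomy only for G₂.

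### Previous results

Gromov [G1] and Landweber [L] proved the first assertion of Theorem A when $H^i(M;\mathbb Z)=0$ for $i>n$. Adachi [A] extended this to homotopy dimension $n+1$. Their work covers all open manifolds of dimension at most 6; see the account in [TY]. Samuelsen [Sa] recently obtained complex structures on open almost complex 8-manifolds. Theorem A has no restriction on dimension or topology.

Crowley and Nordström [CN] proved an h-principle for cocalibrated G₂-structures, so the (G₂, Spin(7)) case of Theorem C is essentially due to them. Each of the two half-flat equations separately satisfies an h-principle [D, Ma]. Manifolds that immerse in Euclidean space of the appropriate dimension are covered by classical immersion theory. To my knowledge, Theorem B and the other cases of Theorem C were not known in general.

### Method

By Haefliger's theory, Theorem A is a lifting problem for classifying spaces. In the dimensions that matter, there is a single obstruction, a stable Euler class. A transfer argument places this class in a divisible group whose elements come from finite groups of diagonal matrices. Explicit foliations by torus orbits show that all such elements are killed by one fixed integer. A divisible group of bounded exponent is zero, so the obstruction vanishes.

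The use of the transfer with roots of unity is borrowed from the homology of Lie groups made discrete [Mi]. Finite groups were used to study Haefliger's spaces in [BH]. Our foliations are variants of the quotient constructions of Cox [C] and Meersseman [Me].

## 2. Tools

An open $m$-manifold has the homotopy type of a CW complex of dimension at most $m-1$. We use Gromov's h-principle [G2]:

**(G)** *On an open manifold $M$, every formal solution of an open, $\mathrm{Diff}(M)$-invariant differential relation is homotopic, through formal solutions, to a genuine solution.*

**Lemma 1.** *Let $M$ and $X$ have the same dimension and carry $G$-structures $P_M$ and $P_X$, with $M$ open. Suppose $g^*P_X\cong P_M$ as principal bundles, for some continuous $g:M\to X$. Then $P_M$ is homotopic to $\varphi^*P_X$ for some local diffeomorphism $\varphi:M\to X$.*

*Proof.* The isomorphism gives a fibrewise isomorphism $TM\to TX$ that pulls $P_X$ back to $P_M$. By (G), it is homotopic through fibrewise isomorphisms to some $d\varphi$. Pull back $P_X$ along this homotopy. ∎

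In Sections 2–5, $G$ is U(n) or SU(n), and $G_{\mathbb C}$ is its complexification. Since $G_{\mathbb C}/G$ is contractible, we identify $BG$ with $BG_{\mathbb C}$. Likewise, homotopy classes of $G$-structures and of $G_{\mathbb C}$-structures are the same.

Let $\Gamma$ be the étale groupoid of germs of biholomorphisms of $\mathbb C^n$ whose derivative lies everywhere in $G_{\mathbb C}$. A *$\Gamma$-manifold* is a complex $n$-manifold, with a holomorphic volume form if $G=\mathrm{SU}(n)$. Differentiation gives a map $B\Gamma\to BG$, which classifies the universal normal bundle $\nu$.

A holomorphic foliation of codimension $n$ on $Y$, with a transverse holomorphic volume form if $G=\mathrm{SU}(n)$, has a classifying map $Y\to B\Gamma$. This map pulls $\nu$ back to the normal bundle of the foliation. Up to homotopy it is compatible with transverse pullback. We use the following case of Haefliger's classification theorem [H]:

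**(H)** *Let $M$ be an open $2n$-manifold. Every real fibrewise isomorphism $TM\to\nu$ is homotopic, through such maps, to the classifying bundle map of a $\Gamma$-manifold structure on $M$.*

Our main task is to prove the following.

**Theorem D.** *Every map to $BG$ from a CW complex of dimension at most $2n-1$ lifts, up to homotopy, to $B\Gamma$.*

*Proof of Theorem A from Theorem D.* The classifying map of the given $G_{\mathbb C}$-structure lifts to $B\Gamma$. Hence there is a bundle map $TM\to\nu$ preserving $G_{\mathbb C}$-structures. Apply (H), and pull back the structure of $\nu$ along the resulting homotopy. ∎

## 3. Connectivity of the fibre

Let $F$ be the homotopy fibre of $B\Gamma\to BG$, realized as the $G_{\mathbb C}$-frame bundle of $\nu$. For U(n), the next lemma is Landweber's theorem [L]. We include a proof that also covers SU(n).

**Lemma 2.** *$F$ is $(n-1)$-connected.*

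*Proof.* The $G_{\mathbb C}$-frame bundle of any $\Gamma$-manifold $X$ has a map $\mathrm{Fr}(X)\to F$. These maps are natural up to homotopy under local isomorphisms. In particular, the standard frame gives a map $\mathbb C^n\to F$. For $0\le k<n$, we show that any map $S^k\to F$ is homotopic to the composite
$$S^k\subset\mathbb R^{k+1}\subset\mathbb C^n\to F,$$
which is null-homotopic.

Let $O$ be an open tubular neighbourhood of $S^k$ in $\mathbb R^n$. Extend the given map to $X=O\times\mathbb R^n$ by retraction. Since $TX$ is trivial, this gives a fibrewise isomorphism $TX\to\nu$. By (H), $X$ has a $\Gamma$-manifold structure for which our map factors, up to homotopy, through a map $s:O\to\mathrm{Fr}(X)$.

Consider the condition on maps $\varphi:O\to X$ that $\partial_1\varphi,\dots,\partial_n\varphi$ be a complex frame. It is open and $\mathrm{Diff}(O)$-invariant, and $s$ is a formal solution. By (G), there is a solution whose frame is homotopic to $s$ through complex frames. Approximate it in $C^1$ near $S^k$ by a real analytic map, and complexify. This gives a local biholomorphism $\Phi$ from a neighbourhood of $S^k$ in $\mathbb C^n$ to $X$, with $d\Phi|_{S^k}$ homotopic to $s|_{S^k}$. Naturality finishes the proof for U(n).

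For SU(n), write $\Phi^*\Omega_X=j\,dz$, where $dz=dz_1\wedge\dots\wedge dz_n$. The frame $s$ has volume 1, so $j:S^k\to\mathbb C^*$ is null-homotopic. Write points near $S^k$ as $(r\zeta,w)$, where $\zeta\in\mathbb C^{k+1}$, $\sum\zeta_i^2=1$, $r\in\mathbb C$ is near 1, and $w\in\mathbb C^{n-k-1}$. Define
$$\Psi(r\zeta,w)=(r'\zeta,w),\qquad \frac{(r')^{k+1}-1}{k+1}=\int_1^r j(t\zeta,w)\,t^k\,dt,$$
with $r'$ near 1. Then $\Psi^*dz=j\,dz$, and $\Psi$ fixes $\{r=1\}$ pointwise. Along $S^k$, its derivative multiplies the radial direction by $j$, so it is homotopic to the identity.

Thus $\Phi\circ\Psi^{-1}$ is defined near $S^k$ and preserves volume forms. Its derivative along $S^k$ is homotopic to $s$ through complex frames. Rescaling the first vector of each frame turns this into a homotopy through frames of volume 1. Naturality again finishes the proof. ∎

## 4. Proof of Theorem D

### 4.1 The Euler class

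We work with spectra parametrized over $BG$, that is, local systems of spectra [MS]. Given a space $Z\to BG$ with homotopy fibre $F_Z$, let $\langle Z\rangle$ be its fibrewise suspension spectrum. Its fibre is $\Sigma^\infty(F_Z)_+$. Put $\mathbb S=\langle BG\rangle$. For a map $Z'\to Z$ over $BG$, let $\langle Z,Z'\rangle$ be the cofibre of $\langle Z'\rangle\to\langle Z\rangle$.

The space $BG$ is simply connected, with free homology of finite type concentrated in even degrees. It therefore has a CW model of finite type with only even-dimensional cells. Let $K$ be its $2n$-skeleton.

For a parametrized spectrum $C$ with fibre $C_0$, let $\pi(C)$ be the abelian group of homotopy classes of maps $\mathbb S\to C$ over $K$. Filtering the finite complex $K$ by skeleta gives the following standard facts.

- **(P1)** The group $\pi(C)$ has a filtration with $n+1$ successive quotients. They are subquotients of finite sums of copies of $\pi_i(C_0)$, for $i=0,2,\dots,2n$.
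- **(P2)** The functor $\pi$ is exact on cofibre sequences and commutes with sequential homotopy colimits.
- **(P3)** If all homotopy groups of $C_0$ are $\mathbb Q$-vector spaces, then so is $\pi(C)$.

Define
$$A(Z)=\pi\langle BG,Z\rangle,$$
and let $e(Z)\in A(Z)$ be the class of the quotient map $\mathbb S\to\langle BG,Z\rangle$. A map $Z\to B\Gamma$ induces a homomorphism $A(Z)\to A(B\Gamma)$. Write $I(Z)$ for its image. This subgroup depends only on the homotopy class of the map. If the map factors up to homotopy through $Y\to B\Gamma$, then $I(Z)\subset I(Y)$.

The following criterion is standard; compare [KW].

**Lemma 3.** *Suppose $F_Z$ is $c$-connected, with $c\ge1$, and $e(Z)=0$. Then $Z\to BG$ has a homotopy section over every subcomplex of $K$ of dimension at most $2c+1$.*

*Proof.* Let $Z^\sharp\to BG$ be the fibrewise homotopy fibre of $\Omega^\infty\langle Z\rangle\to\Omega^\infty\mathbb S$ over the unit section. Since $e(Z)=0$, the identity of $\mathbb S$ lifts to $\langle Z\rangle$ over $K$. So $Z^\sharp$ has a section over $K$.

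On a fibre, after a base point is chosen, the natural map $Z\to Z^\sharp$ is the stabilization map $F_Z\to\Omega^\infty\Sigma^\infty F_Z$. By Freudenthal's theorem it is $(2c+1)$-connected. Obstruction theory now lifts the section to $Z$ in the stated range. ∎

### 4.2 The Euler class lies in a divisible subgroup

Let $T\subset G$ be the diagonal maximal torus, $N$ its normalizer, and $W=N/T$. Let $N_0\subset N$ consist of the matrices whose nonzero entries are roots of unity, and let $T_0=N_0\cap T$. Give $N_0$ and $T_0$ the discrete topology. Signed permutation matrices show that $N_0/T_0=W$.

Taking germs of linear maps at $0$ gives a map $BN_0\to B\Gamma$ over $BG$. We use this map also for subgroups of $N_0$.

**Proposition 4.** *The class $e(B\Gamma)$ lies in a divisible subgroup of $I(BT_0)$.*

*Proof.* Write $T=\mathbb R^r/\mathbb Z^r$, so that $T_0=\mathbb Q^r/\mathbb Z^r$. The homotopy fibre of $BT_0\to BT$ is $K(\mathbb Q^r,1)$. This has the mod $p$ homology of a point for every prime $p$. Hence the fibre of $\langle BT,BT_0\rangle$ has zero mod $p$ homology for every $p$. It is bounded below, so its homotopy groups are $\mathbb Q$-vector spaces.

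The map $BT_0\to BT$ is a $W$-equivariant map of $W$-coverings lying over $BN_0\to BN$. Thus
$$q:\langle BT,BT_0\rangle\longrightarrow\langle BN,BN_0\rangle$$
is the projection to the homotopy orbits of $W$. Its source is rational and $W$ is finite. Therefore $q$ has a right inverse $s$, obtained by averaging over $W$.

The bundle $BN\to BG$ has fibre the closed manifold $G/N$, whose Euler characteristic is 1. The fibrewise transfer of Becker and Gottlieb [BG] is a map $\mathbb S\to\langle BN\rangle$ whose composite with the projection to $\mathbb S$ has degree $\chi(G/N)$ on each fibre. This composite is therefore an equivalence, and the projection has a right inverse $\tau$.

Let $x\in\pi\langle BT,BT_0\rangle$ be the class of
$$\mathbb S\xrightarrow{\ \tau\ }\langle BN\rangle\longrightarrow\langle BN,BN_0\rangle\xrightarrow{\ s\ }\langle BT,BT_0\rangle .$$
The map of pairs $(BT,BT_0)\to(BG,BN_0)$ factors through $(BN,BN_0)$. Since $s$ and $\tau$ are right inverses, it sends $x$ to $e(BN_0)$. The same map of pairs also factors through $(BG,BT_0)$. Consequently $e(B\Gamma)$ lies in the image of
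$$\pi\langle BT,BT_0\rangle\longrightarrow A(BT_0)\longrightarrow A(B\Gamma).$$
By (P3) the first group is a $\mathbb Q$-vector space, so this image is divisible. ∎

### 4.3 Torus foliations give a uniform exponent

Let $\pi_b^s$ be the stable homotopy groups of spheres, which are finite for $b\geq1$. Put
$$\ell_0=\prod_{b=1}^{2n}|\pi_b^s|,\qquad \ell=\ell_0^{\,n+1}.$$

**Proposition 5.** *For every finite subgroup $D\subset T$, we have $\ell\cdot I(BD)=0$.*

*Proof.* It suffices to prove this after localizing at each prime $p$. Fix $p$. Enlarging $D$ only enlarges $I(BD)$, so assume that $D$ contains all elements of order $p$ in $T$. We construct a foliated manifold $Y$ such that
$$I(BD)\subset I(Y)\qquad\text{and}\qquad \ell\cdot A(Y)_{(p)}=0 .$$

**Step 1: weights.** Let $H=(\mathbb C^*)^n$ be the group of all invertible diagonal matrices. Let $x_1,\dots,x_n$ be the standard basis of its character lattice $\mathbb Z^n$, and put $\sigma=x_1+\dots+x_n$. The characters trivial on $D$ form a sublattice $L$ of finite index. Choose $\chi_1,\dots,\chi_n\in L$ such that:

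- (a) any $n$ of $x_1,\dots,x_n,\chi_1,\dots,\chi_n$ are linearly independent;
- (b) if $G=\mathrm{SU}(n)$, then $\chi_1+\dots+\chi_n=-\sigma$.

To see that this is possible, note that (a) says that all minors of the matrix with rows $\chi_j$ are nonzero. This is a Zariski open condition. The Cauchy matrix $(1/(i+j))$, with each column rescaled to have sum $-1$, satisfies both conditions over $\mathbb Q$. For U(n), use that $L^n$ is Zariski dense in the space of matrices. For SU(n), we have $\sigma\in L$, so the points of $L^n$ satisfying (b) are Zariski dense in the affine space defined by (b).

Since $D$ contains all elements of order $p$,
$$\chi_j\in p\mathbb Z^n\ \text{ for }\mathrm U(n),\qquad \chi_j\in p\mathbb Z^n+\mathbb Z\sigma\ \text{ for }\mathrm{SU}(n).\tag{1}$$

**Step 2: the foliation.** Let $H$ act on $\mathbb C^{2n}$, with coordinates $(z,w)$, with weight $x_i$ on $z_i$ and weight $\chi_j$ on $w_j$. Let $\mathcal U$ be the set of points with at least $n$ nonzero coordinates. By (a), all stabilizers in $\mathcal U$ are finite. The orbits therefore form a holomorphic foliation of $\mathcal U$ of codimension $n$. The complement of $\mathcal U$ is a finite union of subspaces of complex codimension $n+1$, so $\mathcal U$ is $2n$-connected.

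Let $E=(\mathbb C^{n+1}\setminus0)^n$, with $H$ acting on the $i$-th factor through $x_i$. This action is free and proper, and $E$ is also $2n$-connected. Put
$$Y=(\mathcal U\times E)/H.$$
This complex manifold is a bundle over $(\mathbb{CP}^n)^n$ with fibre $\mathcal U$, and has finitely generated homology. The foliation of $\mathcal U\times E$ with leaves $(\text{orbit})\times E$ descends to a holomorphic foliation of $Y$ of codimension $n$.

For SU(n), let $\xi_1,\dots,\xi_n$ be the vector fields generating the action on $\mathcal U$. The form
$$\iota_{\xi_1}\cdots\iota_{\xi_n}(dz\wedge dw)\tag{2}$$
is nowhere zero and is annihilated by each $\iota_{\xi_i}$. By (b) it is $H$-invariant. It thus defines a transverse holomorphic volume form on $Y$. Its restriction to the slice $w=\mathbf 1=(1,\dots,1)$ is $\pm\det(\chi_1,\dots,\chi_n)\,dz$. Rescale (2) by a constant so that this restriction is $dz$.

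In both cases we obtain a map $Y\to B\Gamma$.

**Step 3: $I(BD)\subset I(Y)$.** The slice $\mathbb C^n\times\{\mathbf 1\}$ lies in $\mathcal U$. It is transverse to the orbits because the $\chi_j$ are independent. It is preserved by $D$, which acts on it in the standard way. Hence the map
$$(\mathbb C^n\times E)/D\longrightarrow Y,\qquad [z,u]\longmapsto[(z,\mathbf 1),u],$$
is transverse to the foliation. It pulls the foliation back to the one given by $z=\text{const}$, with transverse volume form $dz$ in the SU(n) case.

Restricting to $z=0$, we see that $E/D\to BD\to B\Gamma$ factors up to homotopy through $Y$. The map $E/D\to BD$ is $(2n+1)$-connected. By (P1) and (P2), $A(E/D)\to A(BD)$ is onto. Thus $I(BD)=I(E/D)\subset I(Y)$.

**Step 4: the homology of $F_Y$.** Since $\mathcal U\times E$ is $2n$-connected, the map
$$\mathbb F_p[x_1,\dots,x_n]=H^*(BH;\mathbb F_p)\longrightarrow H^*(Y;\mathbb F_p)\tag{3}$$
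is an isomorphism in degrees at most $2n$. The normal bundle of the foliation is the quotient of the bundle associated with $\mathbb C^{2n}$ by the trivial bundle with fibre $\mathrm{Lie}(H)$. Its total Chern class is therefore the image of
$$1+c_1+c_2+\cdots=\prod_i(1+x_i)\prod_j(1+\chi_j).$$

Let $s_1=\sigma,s_2,\dots,s_n$ be the elementary symmetric polynomials. They form a regular sequence in $\mathbb F_p[x_1,\dots,x_n]$.

- For U(n), (1) gives $c_i=s_i$ for $1\le i\le n$.
- For SU(n), (1) gives $c_i\equiv s_i$ modulo $\sigma$. So $\sigma,c_2,\dots,c_n$ is a homogeneous regular sequence, and hence so is $c_2,\dots,c_n$.

In both cases, the polynomial generators $c_i$ of $H^*(BG;\mathbb F_p)$ give a regular sequence in $\mathbb F_p[x_1,\dots,x_n]$.

The Eilenberg–Moore spectral sequence for $H^*(F_Y;\mathbb F_p)$ starts from the cohomology of the Koszul complex
$$H^*(Y;\mathbb F_p)\otimes\Lambda(y_i),\qquad \deg y_i=2i-1,\quad dy_i=c_i,$$
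with one $y_i$ for each generator. By (3), in total degrees at most $2n$ this agrees with the Koszul complex of a regular sequence in $\mathbb F_p[x_1,\dots,x_n]$. The cohomology of the latter is the quotient ring, which is concentrated in even degrees. Hence $H^j(F_Y;\mathbb F_p)=0$ for odd $j\le 2n-1$. The integral homology of $F_Y$ is finitely generated, so
$$H_j(F_Y;\mathbb Z)_{(p)}=0\qquad\text{for odd } j\le 2n-1.\tag{4}$$

**Step 5: the exponent.** The fibre $C_0$ of $\langle BG,Y\rangle$ is connective, and $H_i(C_0)=\widetilde H_{i-1}(F_Y)$. Consider the Atiyah–Hirzebruch spectral sequence
$$H_a(C_0;\pi_b^s)\Longrightarrow\pi_{a+b}(C_0)$$
in an even total degree $i\le2n$. By (4), the term with $b=0$ vanishes after localization at $p$. Each term with $b\ge1$ is killed by $|\pi_b^s|$. So $\ell_0$ kills $\pi_i(C_0)_{(p)}$. By (P1), $\ell$ kills $A(Y)_{(p)}$. ∎

### 4.4 Conclusion

The group $T_0$ is an increasing union of finite subgroups. By (P2) and Proposition 5, $\ell\cdot I(BT_0)=0$. Hence every divisible subgroup of $I(BT_0)$ is zero, and Proposition 4 gives
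$$e(B\Gamma)=0 .$$
By Lemmas 2 and 3, $B\Gamma\to BG$ has a homotopy section over the $(2n-1)$-skeleton. Cellular approximation proves Theorem D, and with it Theorem A. ∎

**Remark.** For U(n), Adachi [A] showed that $F$ is $n$-connected. Lemma 3 then gives a section over all of $K$, which is also the $(2n+1)$-skeleton. So Theorem D holds for U(n) up to dimension $2n+1$. This is sharp. Bott's vanishing theorem [Bo] gives $c_1(\nu)^{n+1}=0$ in real cohomology, so the bundle $\mathcal O(1)\oplus\mathbb C^{n-1}$ on $\mathbb{CP}^{n+1}$ does not lift.

## 5. Kähler and Calabi–Yau metrics

Gromov's theorem will give an approximate solution of the complex Monge–Ampère equation. The next lemma corrects it outside a family of small balls. It needs neither completeness nor curvature bounds.

**Lemma 6.** *There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $(M,\omega)$ be a connected Kähler $n$-fold, and let $f$ be smooth with $|f|<\varepsilon$. Then there are a locally finite family of disjoint smooth closed balls $\beta_i$ and a smooth function $v$ on $M'=M\setminus\bigcup\beta_i$ such that*
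$$\omega+i\partial\bar\partial v>0,\qquad(\omega+i\partial\bar\partial v)^n=(1+f)\,\omega^n .$$

*Proof.* Write the equation as $\Delta v+Q(v)=f$. Here $\Delta v=\operatorname{tr}_\omega i\partial\bar\partial v$, and $Q$ collects the terms of degrees $2,\dots,n$ in $i\partial\bar\partial v$. Below, $\eta>0$ is small and $c,C$ are positive constants. All three depend only on $n$, and not on $\varepsilon$. Let $B_r\subset\mathbb C^n$ be the ball of radius $r$.

**Step 1: a slowly varying scale.** Call $r>0$ *admissible at $x$* if there is a holomorphic embedding $\kappa:B_{10}\to M$, with $\kappa(0)=x$, such that:

- the metric of $r^{-2}\kappa^*\omega$ is $\eta$-close in $C^1$ to the Euclidean metric;
- $|d(f\circ\kappa)|\le\varepsilon$.

All sufficiently small $r$ are admissible, locally uniformly in $x$. Choose a continuous $r_0>0$ such that every $r\le r_0(x)$ is admissible at $x$, and set
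$$\rho(x)=\inf_y\big(r_0(y)+\eta\operatorname{dist}(x,y)\big).$$
Then $0<\rho\le r_0$, and $\rho$ is $\eta$-Lipschitz. Fix charts $\kappa_x$ as above with $r=\rho(x)$. On the image of $\kappa_x$ we have $\rho/\rho(x)=1+O(\eta)$. Define
$$\|h\|_0=\sup_x\|h\circ\kappa_x\|_{C^{0,1/2}(B_1)},\qquad \|v\|_2=\sup_x\rho(x)^{-2}\|v\circ\kappa_x\|_{C^{2,1/2}(B_1)} .$$
By Cauchy's estimates, transition maps between nearby charts have uniformly bounded derivatives. So replacing $B_1$ by a fixed smaller ball gives uniformly equivalent norms. Also $\|f\|_0\le C\varepsilon$.

Choose a maximal family of pairwise disjoint balls $\beta_i=\kappa_{x_i}(\overline B_1)$. Nearby balls have comparable sizes, so comparing volumes shows that the family is locally finite. By maximality, every $\kappa_x(\overline B_1)$ meets some $\beta_i$. Hence the sets $\kappa_{x_i}(B_3)$ cover $M$.

**Step 2: a uniform estimate.** Put $M^\circ=M\setminus\bigcup\kappa_{x_i}(\overline B_{1/4})$. On the annulus $\frac14\le|z|\le4$, define
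$$b(z)=\frac{4^{2n}-|z|^{-2n}}{4^{2n}-4^{-2n}} .$$
This is 0 on the inner sphere and 1 on the outer sphere. For $|z|\le3$ it is at most some $\theta<1$. Its Euclidean Laplacian is strictly negative. So for small $\eta$, its Laplacian in each rescaled chart is at most $-c$.

Let $\|h\|_0<\infty$, and let $V\Subset M^\circ$ be open with smooth boundary. Solve $\Delta u=h$ in $V$ with $u=0$ on $\partial V$, and put $m=\sup_V|u|/\rho^2$. The maximum principle, applied on the part of $V$ in the $i$-th annulus, gives
$$\rho(x_i)^{-2}|u|\le\big((1+C\eta)\,m+c^{-1}\sup|h|\big)\,b .$$
Since the sets $\kappa_{x_i}(B_3)$ cover $M$,
$$m\le(1+C\eta)\,\theta\,\big((1+C\eta)\,m+c^{-1}\sup|h|\big).$$
Fix $\eta$ so small that $(1+C\eta)^2\theta<1$. Then, independently of $V$,
$$|u|\le C\rho^2\sup|h|.\tag{5}$$

**Step 3: a right inverse away from the balls.** Exhaust $M^\circ$ by an increasing sequence of such sets $V$. If $h$ has one sign, the corresponding solutions form a monotone sequence. Any $h$ with $\|h\|_0<\infty$ is a difference of two nonnegative functions of finite norm. By (5) and interior Schauder estimates, the solutions therefore converge to a solution $u$ of $\Delta u=h$ on $M^\circ$. The limit depends linearly on $h$ and satisfies (5).

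Let $\psi$ equal 1 outside the balls $\beta_i$. In each $\beta_i$, let it be given in the chart by one fixed smooth function that vanishes on $B_{1/2}$ and equals 1 near $|z|=1$. Set $Ph=\psi u$, extended by zero. Interior Schauder estimates and (5) give
$$\|Ph\|_2\le C\|h\|_0,\qquad \Delta Ph=h\ \text{ on }M'.$$

**Step 4: contraction.** For $\|v\|_2,\|v'\|_2\le1$,
$$\|Q(v)-Q(v')\|_0\le C\big(\|v\|_2+\|v'\|_2\big)\|v-v'\|_2 .$$
If $\varepsilon$ is small, the map $h\mapsto f-Q(Ph)$ is therefore a contraction of a ball of radius $C\varepsilon$ in the Banach space defined by $\|\cdot\|_0$. Let $h$ be its fixed point, and put $v=Ph$. Then $\Delta v+Q(v)=f$ on $M'$. The bound $\|v\|_2\le C\varepsilon$ gives positivity, and elliptic regularity gives smoothness on $M'$. ∎

*Proof of Theorem B for U(n) and SU(n).* We may assume that $M$ is connected. By Theorem A, we may also assume that the underlying $G_{\mathbb C}$-structure makes $M$ a $\Gamma$-manifold $X$, with complex structure $J$. Let $\omega_0$ be the Hermitian form of the $G$-structure, and put $\mu=\omega_0^n$. For SU(n), $\mu$ is the standard constant multiple of $\Omega\wedge\overline\Omega$, where $\Omega$ is the holomorphic volume form.

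Impose the following conditions on maps $(\varphi,u):M\to X\times\mathbb R$:

1. $\varphi$ is a local diffeomorphism;
2. $\omega=i\partial\bar\partial u$, computed with respect to $\varphi^*J$, is positive;
3. $|\varphi^*\mu/\omega^n-1|<\varepsilon$.

They define an open, $\mathrm{Diff}(M)$-invariant relation on 2-jets. For a formal solution, take at each point the 2-jet of the identity, together with the 2-jet having $u=0$, $du=0$, Hermitian Hessian, and $i\partial\bar\partial u=\omega_0$.

By (G), there is a genuine solution with $d\varphi$ homotopic to the identity through fibrewise isomorphisms. The $G_{\mathbb C}$-structure pulled back by $\varphi$ is homotopic to the original one, and $\omega$ is a Kähler form for it. This proves the U(n) case.

For SU(n), apply Lemma 6 with $1+f=\varphi^*\mu/\omega^n$. Then $(\omega+i\partial\bar\partial v,\ \varphi^*\Omega)$ is a torsion-free SU(n)-structure on $M'$.

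The pair $(M,M')$ is $(2n-1)$-connected, and $M$ has homotopy dimension at most $2n-1$. So the identity of $M$ is homotopic to a map $g:M\to M'$. The $\mathrm{SL}(n,\mathbb C)$-bundle of $M'$ is the restriction of that of $M$. Hence $g$ pulls the SU(n)-bundle of $M'$ back to a bundle isomorphic to the original one. Lemma 1 completes the proof. ∎

## 6. The exceptional groups

Let $\lambda\in H^4(B\mathrm{Spin};\mathbb Z)$ be the generator with $2\lambda=p_1$. It reduces to $w_4$ modulo 2. On a connected spin $m$-manifold, compact or not, Wu's formulas for compactly supported mod 2 classes give
$$Sq^2a=0\quad(a\in H_c^{m-2}),\qquad Sq^4a=w_4\,a\quad(a\in H_c^{m-4}).\tag{6}$$

*Proof of Theorem B for G₂.* Let $M$ be a connected open 7-manifold with a G₂-structure. It has homotopy dimension at most 6.

We have $\pi_i(\mathrm G_2)=0$ for $i=1,2,4,5$. Since $\mathrm{Spin}(7)/\mathrm G_2=S^7$, the inclusion induces $\pi_3(\mathrm G_2)\cong\pi_3(\mathrm{Spin}(7))=\mathbb Z$. Thus $\lambda:B\mathrm G_2\to K(\mathbb Z,4)$ is 7-connected, and G₂-bundles over $M$ are classified by $\lambda$.

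The operation $Sq^4$ vanishes on classes of degree 3. By (6) and Poincaré duality, $w_4(M)=0$. Hence $\lambda(M)=2x$ for some $x\in H^4(M;\mathbb Z)$. For $a\in H^1_c(M;\mathbb Z/2)$, (6) and the Cartan formula give
$$0=Sq^2(xa)=(Sq^2x)\,a,$$
because $Sq^1x=0$ and $Sq^2a=0$. So $Sq^2x=0$. On a complex of dimension at most 6, this class is the only obstruction to lifting $x:M\to K(\mathbb Z,4)$ to $S^4$.

Bryant and Salamon [BS] constructed a metric with holonomy G₂ on $X=\Lambda^2_-S^4$, which is homotopy equivalent to $S^4$. The bundle $TS^4$ is stably trivial and $p_1(\Lambda^2_-)[S^4]=\pm4$. So $\lambda(X)=2\iota$ for a generator $\iota$ of $H^4(X;\mathbb Z)$.

By the preceding discussion there is $g:M\to X$ with $g^*\iota=x$. Then $g^*\lambda(X)=\lambda(M)$, so $g$ pulls the G₂-bundle of $X$ back to that of $M$. By Lemma 1, the given structure is homotopic to the pullback of the Bryant–Salamon structure under a local diffeomorphism. The Bryant–Salamon metric is real analytic, so its local holonomy at every point is G₂. The pullback therefore has holonomy exactly G₂. ∎

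*Proof of Theorem B for Spin(7).* Let $M$ be a connected open 8-manifold with a Spin(7)-structure. We show that the structure reduces to SU(4). The result then follows from Section 5, since a torsion-free SU(4)-structure induces a torsion-free Spin(7)-structure.

Let $V$ be the rank 7 bundle associated with $\mathrm{Spin}(7)\to\mathrm{SO}(7)$. A reduction to $\mathrm{Spin}(6)=\mathrm{SU}(4)$ is a unit section of $V$. Since $M$ has homotopy dimension at most 7, the only obstruction is the Euler class of $V$. This is the integral Bockstein of $w_6(V)$, so we must show that $w_6(V)$ has an integral lift.

The classes $\lambda$ of the vector and spin representations both generate $H^4(B\mathrm{Spin}(7);\mathbb Z)$. Hence $w_4(V)=w_4(M)$, which we denote by $w_4$. Since $V$ is spin, $w_6(V)=Sq^2w_4$. For $a\in H^2_c(M;\mathbb Z)$, (6) gives, modulo 2,
$$w_6(V)\,a=Sq^2(w_4a)+w_4a^2=Sq^4(a^2)=a^4 .\tag{7}$$

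Identify $H_6(M;\mathbb Z)$ with the countable group $H^2_c(M;\mathbb Z)$. Let $R$ be the subgroup of those $a$ for which $\int_M abcd=0$ for all $b,c,d\in H^2_c(M;\mathbb Z)$. The quotient by $R$ is a countable subgroup of a countable product of copies of $\mathbb Z$. It is therefore free, by Specker's theorem [Sp].

By (7), the homomorphism $H_6(M;\mathbb Z)\to\mathbb Z/2$ defined by $w_6(V)$ vanishes on $R$. So it lifts to a homomorphism to $\mathbb Z$. The map $\mathrm{Ext}(H_5(M),\mathbb Z)\to\mathrm{Ext}(H_5(M),\mathbb Z/2)$ is onto. The universal coefficient theorem now shows that $w_6(V)$ has an integral lift. ∎

## 7. Generalized Killing spinors

*Proof of Theorem C.* In each case, $G$ acts transitively on the unit sphere with stabilizer $G'$. So a $G$-structure on $M\times\mathbb R$ induces a $G'$-structure on $M\times\{0\}$, by means of the positive unit normal. The given $G'$-structure is induced in this way by the product $G$-structure.

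The manifold $M\times\mathbb R$ is open. By Theorem B, the product structure is homotopic to a torsion-free $G$-structure. The structures induced on $M\times\{0\}$ give the required homotopy. At its end, the parallel spinor restricts to a generalized Killing spinor. In dimensions 5 and 6 the induced structure is therefore hypo and half-flat, respectively [CS].

Finally,
$$\mathrm{Spin}(5)/\mathrm{SU}(2)\cong\mathrm{Spin}(6)/\mathrm{SU}(3)\cong\mathrm{Spin}(7)/\mathrm G_2\cong\mathrm{Spin}(8)/\mathrm{Spin}(7)\cong S^7,$$
and an $S^7$-bundle over a complex of dimension at most 7 has a section. So every spin manifold of dimension 5, 6 or 7 has an SU(2)-, SU(3)- or G₂-structure, respectively. Conversely, these groups are simply connected, so a manifold with such a structure is spin. ∎

The same argument gives a Spin(7)-structure on every open spin 8-manifold. Together with Theorem B, this proves the statement in the introduction that every open spin manifold of dimension 6, 7 or 8 has a metric with a parallel spinor.
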